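\documentclass[11pt]{article}
\usepackage{microtype}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumerate}
\usepackage{fullpage}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\vol}{vol}

\title{Computing the Volume of a Four-Dimensional Polytope\\in Subquadratic Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A polytope in $\R^4$ specified by $n$ halfspaces or $n$ points may have $\Theta(n^2)$ faces, and the known ways of finding its exact volume list them. We show that $\O(n^{2-\delta})$ expected arithmetic operations suffice, for an absolute constant $\delta>0$. The same bound holds for deciding whether a four-dimensional convex hull is simplicial. We prove that all but subquadratically many vertices of a simple $4$-polytope lie in large grids, and we sum over each grid by multi-point evaluation.

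On the way we prove Erickson's conjecture for polytopes: a $4$-polytope with $n$ vertices has only $\O(n^{2-\delta})$ non-simplicial facets. We also give an application to three-dimensional Voronoi diagrams.
\end{abstract}

\section{Introduction and problem statement}

Measuring a geometric structure can be cheaper than building it. Moroz and Aronov~\cite{MA} integrate over the overlay of two planar triangulations in near-linear time, although the overlay may have quadratic size. They write the integral as a sum of rational functions attached to the vertices, group the vertices into bipartite cliques, and handle each clique by multi-point evaluation.

This paper carries their scheme over to convex polytopes in four dimensions. An overlay comes with a product structure, since its vertices are crossings of red and blue edges. A polytope comes with none. Most of our work goes into showing that convexity forces such a structure on every $4$-polytope of nearly quadratic complexity.

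\paragraph*{Background and previous work}

The convex hull of $n$ points in $\R^d$, or dually the intersection of $n$ halfspaces, can be constructed in $\O(n\log n+n^{\lfloor d/2\rfloor})$ time~\cite{Chazelle}. For $d=4$, a hull with $f$ faces can be constructed in $\O((n+f)\log^2 f)$ time~\cite{CSY}, but $f$ can be quadratic. To our knowledge, no algorithm with a worst-case exponent below~$2$ was known even when the output is only the volume, the number of facets, or whether the hull is simplicial.

Erickson~\cite{Erickson} proved that the last two tasks need $\Omega(n\log n+n^{\lceil d/2\rceil-1})$ sidedness queries. In that model, building the hull is therefore optimal in every odd dimension. Dimension four was left with a gap between $n\log n$ and $n^2$. His argument relies on polytopes with many non-simplicial facets, and he conjectured that no $4$-polytope or $3$-sphere with $n$ vertices has $\Omega(n^2)$ of them. Nevo, Santos, and Wilson~\cite{NSW} disproved this for spheres and left it open for polytopes. They constructed $4$-polytopes with $\Omega(n^{3/2})$ non-simplicial facets; we know of no earlier upper bound of the form $o(n^2)$.

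Algebraic summation over implicit sets also appears in work on line arrangements~\cite{ARST} and on graph distances~\cite{Cabello}.

\paragraph*{Problem statement and results}

We work in the real RAM, counting arithmetic operations and comparisons. Our algorithms are randomized and always return the exact answer. Below, $\delta$ and $\delta_0$ are positive absolute constants.

\begin{Theorem}\label{thm:volume}
Given $n$ distinct halfspaces in $\R^4$ whose intersection is a $4$-polytope $P$, the volume of $P$ can be computed using $\O(n^{2-\delta})$ expected operations. Given $n$ points affinely spanning $\R^4$, the same bound holds for computing the volume of their convex hull, deciding whether it is simplicial and, if it is, counting its facets.
\end{Theorem}

The algorithm rests on a combinatorial bound:

\begin{Theorem}\label{thm:triangles}
In a simplicial $4$-polytope with $n$ vertices, any family of pairwise edge-disjoint triangular faces has $\O(n^{2-\delta_0})$ members.
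\end{Theorem}

This bound also settles the remaining case of Erickson's conjecture:

\begin{Theorem}\label{thm:erickson}
A $4$-polytope with $n$ vertices has $\O(n^{2-\delta})$ non-simplicial facets.
\end{Theorem}

Section~\ref{sec:vertices} expresses the volume as a sum over vertices. Section~\ref{sec:triangles} proves Theorem~\ref{thm:triangles}. Section~\ref{sec:grids} deduces Theorem~\ref{thm:erickson} and shows that almost all vertices lie in large grids. Section~\ref{sec:cliques} finds these grids without visiting their interiors, and section~\ref{sec:multipoint} sums over them. We assume general position until section~\ref{sec:together}.

\section{How to measure a polytope from its vertices}
\label{sec:vertices}

A \emph{constraint} is an affine function $p(x)=\beta_p-\langle n_p,x\rangle$ on $\R^4$. Constraints are vectors in a five-dimensional space $V$, and $[p_1p_2p_3p_4p_5]$ denotes their determinant. Let $H$ be a set of $n$ constraints such that $P=\{x: p(x)\ge0\text{ for all }p\in H\}$ is a $4$-polytope. \emph{General position} means that any five constraints are linearly independent.

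For $H'\subseteq H$ with $|H'|\ge5$, the set
\[
\K(H')=\{h\in V^*: h(p)\ge0\text{ for all }p\in H'\}
\]
is the cone over a simple $4$-polytope $P(H')$, and $P(H)=P$. We identify points of $P(H')$ with rays of the cone, and name a face by the constraints vanishing on it. Thus a vertex is a quadruple, an edge is a triple, and a $2$-face is a pair. There are $\O(n^2)$ faces. We use two standard facts about a polytope and a function $c\in V$; see~\cite{Ziegler}.
\begin{enumerate}[(F1)]
\item The vertices at which $c$ is negative induce a connected subgraph. The same holds within each face.
\item If $c$ vanishes at no vertex, every $h$ in the cone with $h(c)\le0$ is a nonnegative combination of the negative vertices and their neighbors.
\end{enumerate}

For a vertex $v$ of $P$, let $N_v$ be the matrix of its four normals. Given $\xi\in\R^4$, write $\xi=\sum_{p\in v}\gamma_p(v)\,n_p$.

\begin{Lemma}[Lawrence~\cite{Lawrence}]
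If no $\gamma_p(v)$ is zero, then
\begin{equation}\label{eq:lawrence}
\vol(P)=\sum_v\frac{\langle\xi,v\rangle^4}{24\,|\det N_v|\prod_{q\in v}\gamma_q(v)}.
\end{equation}
\end{Lemma}

Since $\langle\xi,v\rangle=\sum_{p\in v}\gamma_p(v)\beta_p$, differentiation with respect to $\beta_p$ measures the facet $F_p$ of $p$:

\begin{Corollary}
Under the same assumption,
\begin{equation}\label{eq:facet}
\frac{\vol_3(F_p)}{\|n_p\|}=\sum_{v\ni p}\frac{\gamma_p(v)\,\langle\xi,v\rangle^3}{6\,|\det N_v|\prod_{q\in v}\gamma_q(v)}.
\end{equation}
\end{Corollary}

\section{How to rule out many edge-disjoint triangles}
\label{sec:triangles}

After a small perturbation and polarity, Theorem~\ref{thm:triangles} concerns a set $T$ of edges of $P$, any two of which share at most one constraint. We first extract a configuration of constant size from a large $T$. We then show that this configuration cannot exist.

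\subsection{Reduction to a configuration of constant size}

A functional \emph{splits} a set of constraints unless it is positive on all of them or negative on all of them. Fix integers $k,s\ge2$. Consider the tree whose root, on level~$0$, has $s$ children, and whose nodes on levels $1,\dots,k$ have three children each. It has $L=s3^k$ leaves.

Take two copies of this tree and label their leaves by $2L$ distinct constraints. We call them \emph{rows} in the first copy and \emph{columns} in the second. The leaves below a node of level~$1$ form a \emph{bundle}. The labeling is a \emph{configuration} if the following hold.
\begin{enumerate}[(i)]
\item Every row $a$ and column $b$ lie in a triple $\{a,b,c(a,b)\}\in T$. Some $\lambda\in V^*$ is positive on all rows and columns and negative on every $c(a,b)$.
\item Let $\nu$ be a node on one of the levels $1,\dots,k$, and let $p_1,\dots,p_4$ be distinct leaves, of either tree, not below $\nu$. Then $[p_1p_2p_3p_4\,\cdot\,]$ does not split the leaves below $\nu$.
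\item Let $\nu,\nu'$ be the ancestors of a row $a$ and a column $b$ on a common level $\ell\in\{1,\dots,k\}$. If $b_1,b_2,b_3$ are distinct columns not below $\nu'$, then $[c(a,b)\,b_1b_2b_3\,\cdot\,]$ does not split the rows below $\nu$. The same holds with rows and columns exchanged.
\end{enumerate}

\begin{Lemma}\label{lem:exists}
For all $k,s$ there is $\delta_0>0$ such that a configuration exists whenever $n$ is large and $|T|\ge n^{2-\delta_0}$.
\end{Lemma}

\begin{proof}
Put $\rho=n^{-\delta_0}$ and order each triple arbitrarily as $(a,b,c)$. We start by finding $\lambda$. The $\eps$-net theorem~\cite{HW} gives $H_0\subseteq H$, with $5\le|H_0|=\O(\rho^{-2})$, such that every functional nonnegative on $H_0$ is negative on at most $\rho n/4$ constraints. Discard the at most $|H_0|n$ triples with $c\in H_0$. Any other $c$ defines a facet of $P$, so it is negative at some vertex $\lambda_c$ of $P(H_0)$. Discard the triples with $\lambda_c(a)\le0$ or $\lambda_c(b)\le0$. A pair lies in at most one triple, so there are at most $n(\rho n/4+4)$ of these.

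For small $\delta_0$ at least $\rho n^2/2$ triples remain, and $\Omega(\rho^9n^2)$ of them share the same vertex $\lambda=\lambda_c$. Call their ordered pairs $(a,b)$ \emph{marked}, and let $\rho'n^2$ be the number of marked pairs.

Scaled to have value $1$ at an interior point of $P$, the constraints become points in general position in a four-dimensional affine space. Let $\eps$ exceed a suitable constant times $n^{-1/4}$. By the partition theorem~\cite{Matousek}, $H$ has a partition into $\O(\eps^{-4})$ classes such that the classes split by any nonzero functional contain at most $\eps n$ constraints in total.

Let $\theta=(\rho')^{L^2}/C$, where $C=C(k,s)$ is large. Put $\Pi_0=\{H\}$. For $\ell=1,\dots,k$, let $\Pi_\ell$ be the common refinement of $\Pi_{\ell-1}$ and such a partition with parameter $\eps_\ell=\theta/|\Pi_{\ell-1}|$. All the numbers $1/\eps_\ell$ and $|\Pi_\ell|$ are $\rho^{-\O(1)}$, so these partitions exist if $\delta_0$ is small enough.

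We label the two trees independently, from the top down. The \emph{cluster} of a root is $H$. Every other node draws a uniformly random element of its parent's cluster. For a leaf, that element is its label. For a node on level $\ell\le k$, the class of $\Pi_\ell$ containing the element is its cluster. Given the cluster $X$ of a node on level $\ell$, each leaf below the node is uniform in $X$. Moreover $\mathbb{E}[n/|X|]=|\Pi_\ell|$.

For $S\subseteq H$, the $m$ leaves below a node with cluster $X$ all lie in $S$ with probability at least $(|S\cap X|/|X|)^m$, by induction and Jensen's inequality. Apply this to the row tree, with $S$ the set of constraints marked with every column, and then to the column tree. Writing $d(a)$ for the fraction of $b\in H$ with $(a,b)$ marked, we get
\[
\Pr[\text{all row--column pairs are marked}]\ \ge\ \bigl(\mathbb{E}\,|S|/n\bigr)^L\ \ge\ \bigl(\mathbb{E}_a\,d(a)^L\bigr)^L\ \ge\ (\rho')^{L^2}=C\theta.
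\]

It remains to exclude a bounded number of bad events, each of probability at most $\theta$. Two given leaves coincide with probability at most $|\Pi_k|/n\le\theta$.

For (ii), let $\nu$ be on level $\ell$. Condition on all choices outside its subtree, and let $X$ be the cluster of its parent. The functional is now fixed. If it is nonzero, it splits the cluster of $\nu$ with probability at most $\eps_\ell n/|X|$, which has expectation $\theta$.

For (iii), condition on the choices in the column tree outside the subtree of $\nu'$, and let $X$ be the cluster of the parent of $\nu'$. This fixes $b_1,b_2,b_3$ and leaves $(a,b)$ uniform in $H\times X$. For each $c$ with $[c\,b_1b_2b_3\,\cdot\,]\ne0$, at most $\eps_\ell n$ constraints $a$ lie in classes of $\Pi_\ell$ split by this functional. The pair $(a,c)$ determines $b$. So the probability of a marked pair violating (iii) is at most $\eps_\ell n^2/(n|X|)$, again with expectation $\theta$. The exchanged statement is symmetric.

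When the leaves are distinct and all pairs are marked, all the functionals above are nonzero. Taking $C$ larger than the number of bad events completes the proof.
\end{proof}

\subsection{Most pairs of bundles form a grid}

Fix a configuration. For a row $a$ and a column $b$, let $h_{ab}$ be a relative interior point of the edge $\{a,b,c(a,b)\}$. It is nonnegative on $H$, zero on $a$ and $b$, and positive on all other leaves. The next two lemmas also hold with rows and columns exchanged.

\begin{Lemma}\label{lem:convex}
Let $e=\{a,a'\}$ be two rows of one bundle. The images of all the columns in $V/\langle a,a'\rangle\cong\R^3$ span distinct extreme rays of a pointed cone. In the resulting cyclic order, the columns below any node are consecutive.
\end{Lemma}

\begin{proof}
Fix a column $b$, and consider the cone of functionals that vanish on $b$ and are nonnegative on all columns. It contains $h_{ab}$ in its relative interior and $h_{ab}(a)=0$, so some extreme ray $x$ has $x(a)<0$. Since $x$ vanishes on four columns, (ii) gives $x(a')<0$. Adding suitable positive multiples of $h_{ab}$ and $h_{a'b}$ to $x$ yields a functional that vanishes on $a,a',b$ and is positive on every other column. This proves the first claim.

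If the columns below a node were not consecutive, two of them would be separated by the plane through two columns not below the node. This contradicts (ii).
\end{proof}

Thus $e$ orders every column bundle $B$ linearly, up to reversal. Call $y\in V$ \emph{generic} for $e$ if $[aa'ybb']\ne0$ for all distinct columns $b,b'$. Say that $(e,y)$ \emph{turns} in $B$ if this bracket takes both signs on pairs $b<b'$ of $B$.

\begin{Lemma}\label{lem:turn}
For generic $y$, the pair $(e,y)$ turns in at most two bundles.
\end{Lemma}

\begin{proof}
Project the cone of Lemma~\ref{lem:convex} along $y$ to a plane. If $y$ or $-y$ lies in the cone, the projected columns wind once, monotonically, around the origin. Turning then requires a bundle to span an angle greater than $\pi$, which at most one can do. Otherwise the projected columns lie in an open halfplane, and their angle has one local maximum and one local minimum along the cyclic order. There is no turning in a bundle that contains neither.
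\end{proof}

Put $\eta=10^{-7}$. A row bundle $A$ and a column bundle $B$ form a \emph{good pair} if they can be linearly ordered, with the leaves below each node consecutive, so that:
\begin{enumerate}[(G1)]
\item $[aa'a''bb']>0$ and $[aa'bb'b'']>0$ whenever the rows from $A$ and the columns from $B$ are listed in increasing order.
\item The increasing triples of $A$ have a coloring with ten colors and the following property. If $\tau,\tau'$ have the same color and share two rows, then $\ln([\tau'f]/[\tau f])$ varies by at most $\eta$ as $f$ ranges over the pairs in $B$. The same holds with $A$ and $B$ exchanged.
\end{enumerate}

\begin{Lemma}\label{lem:good}
At most $C_k s$ of the $s^2$ pairs of bundles are not good, where $C_k$ depends only on $k$.
\end{Lemma}

\begin{proof}
Discard $(A,B)$ if $(\{a,a'\},a'')$ turns in $B$ for some distinct $a,a',a''\in A$, or if the exchanged event occurs. By Lemma~\ref{lem:turn}, this removes at most $4\cdot27^k s$ pairs. We show that the other pairs satisfy (G1).

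The sign of $[\tau bb']$ determines, up to reversal, the order induced on $B$ by each of the three pairs in a triple $\tau\subseteq A$. Hence all pairs in $A$ induce the same order on $B$, up to reversal, and vice versa. Fix these orders. For increasing arguments, the sign $\sigma_1$ of $[aa'a''bb']$ does not depend on the columns, as there is no turning. It does not depend on the rows either, by Lemma~\ref{lem:convex}. Likewise $[aa'bb'b'']$ has a constant sign $\sigma_2$. Consequently, for $a<a'$ and $b<b'$, the functional $[aa'bb'\,\cdot\,]$ has sign $\sigma_1$ on the rows of $A$ before $a$ or after $a'$, and sign $\sigma_2$ on the columns of $B$ before $b$ or after $b'$.

Take $a^-<a<a^+$ and $b^-<b<b^+$. The functionals that vanish on $a,b$ and are nonnegative on $a^\pm,b^\pm$ form a pointed three-dimensional cone, with $h_{ab}$ in its relative interior. It has at least three extreme rays, which vanish on different pairs from $\{a^\pm,b^\pm\}$. One of these pairs consists of a row and a column, and its ray is positive on the remaining row and column. So $\sigma_1=\sigma_2$. Reversing $A$ if necessary gives (G1).

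For (G2), fix $A$ and let $B$ range over the bundles not discarded with $A$. For triples $\tau=e\cup\{a\}$ and $\tau'=e\cup\{a'\}$ of $A$, put
\[
r(f)=\ln\bigl|[\tau'f]/[\tau f]\bigr|,
\]
and let $I_B$ be the interval spanned by the values of $r$ on the pairs in $B$. If $t$ is interior to $I_B$, then $(e,\,a'\pm\exp(t)\,a)$ turns in $B$ for one choice of sign. By Lemma~\ref{lem:turn}, all but finitely many reals therefore lie in at most four of the intervals $I_B$.

Let $\Gamma_B$ be the graph on the triples of $A$ that joins such $\tau,\tau'$ when $I_B$ is longer than $\eta$. We claim that the number of $B$ for which $\Gamma_B$ is not $10$-colorable is bounded in terms of $k$. Together with its exchanged version, this proves the lemma.

Suppose there are sufficiently many such $B$. We may assume that they all have the same graph $\Gamma$. Pick a pair $f_B$ in each. Fix an edge of $\Gamma$ and a bundle $B$. The intervals have length above $\eta$ and overlap at most fourfold, so at most $4(40+2\eta)/\eta$ bundles $B'$ have $|r(f_{B'})-r(f_B)|\le20$. A greedy selection, followed by the Erd\H os--Szekeres theorem once for each edge, now leaves pairs $f_1,\dots,f_{11}$ along which every function $r$ of an edge of $\Gamma$ is monotone, with steps exceeding $20$.

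Orient an edge from $\tau$ to $\tau'$ if its $r$ increases. This orientation is acyclic. It has a directed path $\tau_1,\dots,\tau_{11}$, since otherwise the length of the longest path ending at a triple would be a $10$-coloring. The matrix $M_{ij}=[\tau_if_j]$ then satisfies
\[
|M_{ij}M_{i'j'}|>\exp(20)\,|M_{ij'}M_{i'j}|\qquad(i<i',\ j<j').
\]
As $\exp(20)>11!$, the diagonal term of $\det M$ outweighs all the others together. But $M$ has rank at most $\dim\bigwedge^2V=10$, a contradiction.
\end{proof}

\subsection{No constraint can cut a grid diagonally}

The next lemma and Lemma~\ref{lem:exists} prove Theorem~\ref{thm:triangles}. The idea is that some $c(a,b)$ must be negative along a thin diagonal band of a grid. However, (G2) makes it nearly a function of the row plus a function of the column, and no such sum has this sign pattern.

\begin{Lemma}
For suitable absolute constants $k$ and $s$, there is no configuration.
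\end{Lemma}

\begin{proof}
Put $\kappa=30$. By Ramsey's theorem, choose $k$ so that every coloring of the triples from $\{1,\dots,k\}$ with $10^4$ colors has a monochromatic set of size $\kappa$. By Lemma~\ref{lem:good}, choose $s$ so that any configuration has good pairs $(A,B)$ and $(A',B')$ with $A\ne A'$ and $B\ne B'$. Suppose a configuration exists.

\emph{Selecting a grid.} Let $a_0\in A$ be the leaf reached by always taking the middle child in the order of $A$. For each level $\ell\le k$, pick one row below the left child and one below the right child of the level-$\ell$ ancestor of $a_0$. Do the same in $B$, around a column $b_0$. Three levels determine a left and a right triple of rows, and a left and a right triple of columns, hence four colors from (G2). Take a monochromatic set of levels $\ell_1>\dots>\ell_\kappa$, and call the leaves picked on level $\ell_i$ by the names $a_{\pm i}$ and $b_{\pm i}$, so that
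\[
a_{-\kappa}<\dots<a_\kappa,\qquad b_{-\kappa}<\dots<b_\kappa.
\]
Let $c=c(a_0,b_0)$. For $1\le u\le\kappa$, condition (iii) on level $\ell_u$ gives:
\begin{itemize}
\item[$(*)$] If $b,b',b''$ are distinct columns $b_j$ with $|j|>u$, then $[c\,bb'b''\,\cdot\,]$ does not split $\{a_i:|i|\le u\}$. The same holds with rows and columns exchanged.
\end{itemize}

Make the same selection in $(A',B')$, obtaining a constraint $c'$, and let $H'$ consist of the selected rows and columns of both pairs. For half-integers $x,y$ with $|x|,|y|<\kappa$, put
\[
e_x=(a_{x-1/2},a_{x+1/2}),\qquad f_y=(b_{y-1/2},b_{y+1/2}),\qquad w_{x,y}=[e_xf_y\,\cdot\,].
\]
By (G1) and Lemma~\ref{lem:convex}, $w_{x,y}$ is positive on the rest of $H'$. So it is a vertex of $P(H')$, which we denote by $(x,y)$. Call it \emph{inner} if $|x|,|y|\le\kappa-3/2$. The four neighbors of an inner vertex are $(x\pm1,y)$ and $(x,y\pm1)$. Call a vertex \emph{negative} if $c$ is negative there. Since $c\notin H'$, it vanishes at no vertex.

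\emph{A negative path leaves the center.} The point $h_{a_0b_0}$ lies in the quadrilateral with vertices $(\pm\frac12,\pm\frac12)$, and $c$ vanishes at it. So one of these four vertices is negative.

Suppose all negative vertices of $P(H')$ are inner vertices of this grid. By (F2), $\lambda$ is a nonnegative combination of the $w_{x,y}$. Since $\lambda(c')<0$, some $w_{x,y}$ is negative on $c'$, and it is not a vertex of the second grid. Exchanging the two good pairs if necessary, we may thus assume that some negative vertex is not an inner vertex of the first grid. By (F1), there is a simple path $\pi$ of negative inner vertices that starts at one of $(\pm\frac12,\pm\frac12)$ and ends where $\max(|x|,|y|)=\kappa-3/2$.

\emph{The path is diagonal.} We first prove:
\begin{itemize}
\item[$(**)$] A negative inner vertex $(x,y)$ with $|y|\ge|x|+3$ is the only negative vertex with first coordinate $x$. The same holds with the coordinates exchanged.
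\end{itemize}
Otherwise, by (F1) in the $2$-face $e_x$, a neighbor $(x,y\pm1)$ is negative too. Let $e_x=(a,a')$, and let $b^-<b<b^+$ be the columns of the two negative vertices. Write
\[
c=\alpha a+\alpha'a'+\beta^-b^-+\beta b+\beta^+b^+.
\]
Evaluating at the two vertices gives $\beta^-<0$ and $\beta^+<0$. Then $h_{ab}(c)\ge0$ gives $\alpha'>0$, and $h_{a'b}(c)\ge0$ gives $\alpha>0$. The functional $\phi=[c\,b^-bb^+\,\cdot\,]$ satisfies $\alpha\phi(a)+\alpha'\phi(a')=0$, so it splits $\{a,a'\}$. This contradicts $(*)$ with $u=|x|+1/2$, and $(**)$ follows.

Next, $\bigl||x|-|y|\bigr|\le2$ all along $\pi$. Indeed, take a first vertex violating this, say with $|y|=|x|+3$. By $(**)$ its predecessor is $(x',y)$ with $|x'|=|x|+1$. On its way to that predecessor, $\pi$ already passed through a vertex with first coordinate $x$, against $(**)$.

Let $\pi'$ be the part of $\pi$ after its last vertex with $\max(|x|,|y|)\le5/2$. There $|x|,|y|\ge3/2$, so $\pi'$ stays in one quadrant. The four quadrants are treated alike, and we assume $x,y>0$. Let $X$ and $Y$ be the ranges of the two coordinates on $\pi'$. Both are intervals containing $7/2,\dots,\kappa-7/2$, so $|X|\ge24$. Each $x\in X$ and each $y\in Y$ occurs in a vertex of $\pi'$. Therefore $(**)$ implies
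\begin{equation}\label{eq:positive}
w_{x,y}(c)>0\qquad\text{for all }(x,y)\in X\times Y\text{ with }|x-y|\ge3.
\end{equation}

\emph{The values are nearly additive.} Let $x,x+1\in X$ and $y,y+1\in Y$. Let $\tau=e_x\cup e_{x+1}$ and $\omega=f_y\cup f_{y+1}$, in increasing order. Then
\begin{equation}\label{eq:quad}
\sum_{i,j\in\{0,1\}}(-1)^{i+j}\,\frac{w_{x+i,y+j}}{[\tau f_{y+j}]\,[e_{x+i}\,\omega]}=0.
\end{equation}
To see this, note that $w_{x+i,y+j}$ takes the value $[\tau f_{y+j}]$ on the row of $\tau$ outside $e_{x+i}$, and the value $[e_{x+i}\,\omega]$ on the column of $\omega$ outside $f_{y+j}$. So the left side vanishes on $\tau\cup\omega$, which spans $V$. (This is the discrete Laplace equation of a net of planar quadrilaterals; see~\cite{BS}.)

With $\tau_0=(a_1,a_2,a_3)$ and $\omega_0=(b_1,b_2,b_3)$, put
\[
Z(x,y)=\frac{w_{x,y}(c)}{[\tau_0f_y]\,[e_x\omega_0]},\qquad \mu=\max_{X\times Y}|Z|>0.
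\]
A chain of fewer than $\kappa$ triples of one color leads from $\tau_0$ to $\tau$, with successive triples sharing two rows. The same holds for $\omega_0$ and $\omega$. Evaluate eq.~\eqref{eq:quad} at $c$. By (G2), it says that an alternating sum of the four values $Z(x+i,y+j)$ vanishes, with positive weights that agree up to a factor of $\exp(2\kappa\eta)$. The unweighted alternating sum thus has absolute value at most $4(\exp(2\kappa\eta)-1)\mu$. Adding at most $\kappa^2$ such sums, we get, for all $x,x'\in X$ and $y,y'\in Y$,
\begin{equation}\label{eq:additive}
|Z(x,y)+Z(x',y')-Z(x,y')-Z(x',y)|\le\mu/10.
\end{equation}

Let $(x,y)$ and $(x',y')$ be vertices of $\pi'$ with $|x-x'|\ge5$. By eq.~\eqref{eq:positive}, the four summands in eq.~\eqref{eq:additive} are all negative. So each has absolute value at most $\mu/10$.

Finally, take any $(x,y)\in X\times Y$, and vertices $(x,y_1)$ and $(x_2,y)$ of $\pi'$. Since $|X|>18$, some vertex $(x_3,y_3)$ of $\pi'$ has $|x_3-x|\ge5$ and $|x_3-x_2|\ge5$. Then $|Z|\le\mu/10$ at $(x,y_3)$, $(x_3,y)$, and $(x_3,y_3)$. By eq.~\eqref{eq:additive}, $|Z(x,y)|\le4\mu/10$. This contradicts the definition of $\mu$.
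\end{proof}

\section{How to cover a polytope by grids}
\label{sec:grids}

We first deduce Erickson's conjecture.

\begin{proof}[Proof of Theorem~\ref{thm:erickson}]
Put $D=\lceil n^{\delta_0/5}\rceil$. The boundary of the polytope can be triangulated, without new vertices, into $\O(n^2)$ tetrahedra. So there are $\O(n^2)$ incidences of facets with vertices and edges. Hence $\O(n^2/D)$ facets have more than $D$ vertices, and $\O(n^2/D)$ edges are \emph{heavy}, meaning that they lie in more than $D$ facets.

Only $\O(n^2/D)$ facets contain two heavy edges with a common endpoint. Indeed, in the vertex figure of that endpoint, such a facet is a face containing two heavy vertices. Joining them by an arc inside the face, for each such face, gives a planar multigraph on the heavy vertices with multiplicities at most two.

Let $F$ be the number of remaining non-simplicial facets. Each has between $5$ and $D$ vertices, and its heavy edges form a matching. So it contains a triple of vertices spanning no heavy edge. Each pair in the triple lies in at most $D$ facets, because a pair that is not an edge lies in at most two. We can therefore greedily keep $F/(3D)$ facets whose triples pairwise share at most one vertex.

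Now retain each vertex with probability $1/D$. With probability at least $D^{-3}/4$, a kept facet retains exactly its triple. That triple is then a triangular face of the hull of the retained vertices, and stays one when they are perturbed into general position. Theorem~\ref{thm:triangles} gives $F=\O(D^4n^{2-\delta_0})$, so the total is $\O(n^{2-\delta_0/5})$.
\end{proof}

We return to the simple polytope $P$ and put $D=n^{\delta_0/2}$. A $2$-face is \emph{long} if it has more than $D$ vertices, and \emph{short} otherwise. There are $\O(n^2/D)$ long faces. A vertex is \emph{balanced} if exactly two of its six pairs are long and these two pairs are disjoint. It is \emph{regular} if, in addition, its four short faces are quadrilaterals.

\begin{Lemma}\label{lem:regular}
All but $\O(n^{2-\delta_0/2})$ vertices of $P$ are regular.
\end{Lemma}

\begin{proof}
An unbalanced vertex lies on two long faces of one facet, or on an edge whose three $2$-faces are short. The adjacency graph of the $2$-faces of a facet is planar, so the first case occurs $\O(n^2/D)$ times. An edge of the second kind shares a $2$-face with fewer than $3D$ edges, so Theorem~\ref{thm:triangles} bounds their number by $\O(Dn^{2-\delta_0})$.

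It remains to count balanced vertices on short faces $F=\{a,b\}$ that are not quadrilaterals. At such a vertex, exactly one of the two edges of $F$ lies on a long face of the facet $a$. If $d(F)$ edges of $F$ do so, then $F$ has at most $2d(F)$ balanced vertices.

Within facet $a$, consider the planar bipartite adjacency graph between the long faces and the short faces with $d(F)\ge3$. By Euler's formula, it has at most six edges per long face. These short faces thus carry $\O(n^2/D)$ balanced vertices altogether. Every other short face has at most four balanced vertices. If it also has an unbalanced vertex, we charge them to it. If it has none, its length is even, by the alternation above, and so it is a quadrilateral.
\end{proof}

Fix a vertex $o$ of $P$, and count it as irregular from now on.

\begin{Lemma}\label{lem:deep}
Let $2\le R\le D/3$. All but $\O(R^2n^{2-\delta_0/2})$ vertices $v$ have the following property. There are distinct constraints $a_i,b_j$, for $-R\le i,j\le R+1$, such that
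\[
v_{ij}=\{a_i,a_{i+1},b_j,b_{j+1}\}
\]
is a regular vertex for all $|i|,|j|\le R$, and $v_{00}=v$.
\end{Lemma}

\begin{proof}
Each edge at a regular vertex lies on exactly one long face. A walk \emph{goes straight} there if it stays on that face. Consider the walks from $v$ made of at most two straight stretches of at most $R$ edges each. If one of them meets an irregular vertex, stop it there and reverse it. Only $\O(R^2)$ reversed walks start at each irregular vertex. So we may assume that all these walks from $v$ meet only regular vertices.

Let $\{a_0,a_1\}$ and $\{b_0,b_1\}$ be the long faces at $v$. Let the $b_j$ define the successive edges of the first, and the $a_i$ those of the second. The members of each sequence are distinct because the faces are long.

We show by induction on $|i|+|j|$ that $v_{ij}$ is a regular vertex with long faces $\{a_i,a_{i+1}\}$ and $\{b_j,b_{j+1}\}$. This is clear if $ij=0$. For $i,j>0$, the face $\{a_i,b_j\}$ is a quadrilateral, since $v_{i-1,j-1}$ is regular. Three of its vertices are $v_{i-1,j-1}$, $v_{i,j-1}$, and $v_{i-1,j}$, so the fourth is $v_{ij}$. It is regular, as it is reached by two straight stretches through $v_{i0}$. The other signs are symmetric. In particular, $a_i\ne b_j$ for all $i,j$.
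\end{proof}

\section{Bipartite clique decomposition}
\label{sec:cliques}

We use two known tools. Any sequence of $q$ ray-shooting or linear-programming queries on $P$ can be answered in total time $(n+q+(nq)^{2/3})\log^{\O(1)}n$~\cite{Chan}. Also, $m$ halfspace counting queries on $m$ points in $\R^{10}$ can be answered in time $m^{19/10}\log^{\O(1)}m$~\cite{Matousek}.

With $\O(n)$ queries of the first kind, we delete the redundant constraints and find a vertex $x_c$ on each facet $c$. Following an edge of $P$ costs one query. Let $c_0$ be the sum of the four constraints of $o$; it is positive on $P$ except at $o$.

Put $r=n^{\delta_0/8}$ and $R=\lceil2r\ln n\rceil$. \emph{Sample} each constraint independently with probability $1/r$, and traverse the graphs of the sampled facets. They have $\O(n^2/r)$ vertices in expectation.

Consider distinct constraints $a_0,\dots,a_{m+1}$ and $b_0,\dots,b_{m'+1}$, where $2\le m,m'\le2R$. They define quadruples $v_{ij}$ as above, and functionals $w_{ij}=[a_ia_{i+1}b_jb_{j+1}\,\cdot\,]$, for $0\le i\le m$ and $0\le j\le m'$. The quadruples with $i\in\{0,m\}$ or $j\in\{0,m'\}$ form the \emph{frame}, and the others are \emph{inner}. This grid is a \emph{candidate} if
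\begin{enumerate}[(i)]
\item its sampled constraints are exactly $a_0,a_{m+1},b_0,b_{m'+1}$;
\item its frame consists of vertices of $P$;
\item every $w_{ij}$ is positive on $c_0$ and on the constraints of the grid outside $v_{ij}$.
\end{enumerate}
Grids with the same set of quadruples are identified. A candidate is \emph{genuine} if its inner quadruples are vertices of $P$ too.

Suppose a grid satisfies (i) and consists of vertices of $P$ other than $o$. Each $w_{ij}$ is then a nonzero multiple of its vertex. All multipliers have the same sign, since $w_{ij}(a_{i+2})=w_{i+1,j}(a_i)$ and $w_{ij}(b_{j+2})=w_{i,j+1}(b_j)$. So the grid is a genuine candidate, after reversing one sequence if necessary.

A run of $R$ constraints misses the sample with probability at most $n^{-2}$. By Lemma~\ref{lem:deep}, the expected number of vertices that are not inner to a genuine candidate is therefore
\begin{equation}\label{eq:left}
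\O(n^2/r+R^2n^{2-\delta_0/2})=\O(n^2/r).
\end{equation}
The inner sets of different genuine candidates are disjoint, as they are connected components of the graph of $P$ with the sampled facets removed.

\begin{Lemma}\label{lem:list}
The expected number of candidates is $\O(n^2/r^2)$. They can be listed in expected time $\O((n^2/r^2)R^{1.91})$.
\end{Lemma}

\begin{proof}
A corner $v_{00}$ has two sampled constraints, and $\O(n^2/r^2)$ vertices do so in expectation. For each of them and each way of naming its constraints, we read off the two sequences by walking along the faces $\{a_0,a_1\}$ and $\{b_0,b_1\}$. Each walk ends at the next sampled constraint, and is abandoned after $2R$ steps. This, and checking (i) and (ii), takes $\O(R)$ lookups in the sampled facets.

For (iii), it suffices to check $w_{ij}(c_0)>0$, to check $[a_ia_{i+1}\,\omega]>0$ for all $i$ and all increasing triples $\omega$ of the forms
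\[
(b_0,b_1,b_j),\qquad(b_0,b_j,b_{j+1}),\qquad(b_j,b_{j+1},b_{j+2}),
\]
and to do the same with the sequences exchanged. Indeed, modulo $a_i,a_{i+1}$, the first two forms say that the $b_j$ are sorted by angle within a halfplane around $b_0$, and the third that they form a convex chain. Each test asks whether all inner products between two sets of $\O(R)$ vectors in $\R^{10}$ are positive. Halfspace counting decides this.
\end{proof}

A candidate need not be genuine, because whole facets may hide behind its frame. To detect them, call the edge of $P$ at a frame vertex a \emph{door} if it is named by the triple shared with an inner quadruple. Let $W$ be the cone spanned by the $w_{ij}$. The \emph{inside} of the candidate is the set $I$ of vertices of $P$ that lie in $W$ but not on the frame. By (iii), $o\notin I$. For a genuine candidate, $I$ is the set of inner vertices.

\begin{Lemma}\label{lem:inside}
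The edges of $P$ with exactly one end in $I$ are the doors. If the candidate is not genuine, then $x_c\in I$ for some $c$.
\end{Lemma}

\begin{proof}
Let $P'$ be defined by the constraints of the grid. The $w_{ij}$ are vertices of $P'$, and an inner one has only grid neighbors. Let $C$ be the set of constraints negative at some $w_{ij}$. A constraint $c\in C$ is positive on the frame, so by (F1) it is negative only at inner vertices of $P'$. By (F2), all vertices of its facet of $P$ lie in $W$, and hence in $I$. This proves the second claim.

Let $uu'$ be an edge of $P$ with $u\in I$. Constraints outside the grid and outside $C$ are positive at $u$. If the edge involves a member of $C$, then $u'\in I$. Otherwise it lies on an edge $E$ of $P'$, and $u$ is a combination of those $w_{ij}$ that lie on $E$. At least one of these is inner, since $u$ is a vertex of $P$ off the frame. So both ends of $E$ belong to the grid and $u'\in W$. Thus either $u'\in I$, or $u'$ is on the frame and the edge is a door. Conversely, the other end of a door lies in $W$ and off the frame.
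\end{proof}

\begin{Lemma}\label{lem:decompose}
In expected time $\O(n^{2-\delta})$, the vertices of $P$ can be partitioned into an explicit list and the inner sets of genuine candidates.
\end{Lemma}

\begin{proof}
Search the graph of $P$ from all the vertices $x_c$, never traversing a door from its frame end. Reject a candidate if the search reaches the inside end of one of its doors.

Every vertex has a permitted walk to $o$. Indeed, take any walk to $o$. If it enters an inside through a door, it later leaves through a door of the same candidate. We replace this excursion by a walk along the frame. Frame edges involve a sampled constraint and doors do not, so each replacement reduces the number of forbidden steps.

By Lemma~\ref{lem:inside}, every candidate that is not genuine is therefore rejected. A genuine candidate is entered, and rejected, only if its inside contains some $x_c$. This happens to at most $n$ of them.

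Now search again from $o$, closing only the doors of the surviving candidates. By the same rerouting, this lists exactly the vertices that are not inner to a survivor. By eq.~\eqref{eq:left}, the two searches make $q=\O(n^2/r+nR^2)=\O(n^{2-\delta_0/8})$ queries in expectation. Their cost, and that of Lemma~\ref{lem:list}, is $\O(n^{2-\delta})$ for small $\delta$.
\end{proof}

\section{Multi-point evaluation}
\label{sec:multipoint}

\subsection{Reduction to double sums of rational functions}

The inner set of a genuine candidate is a bipartite clique: every pair $(a_i,a_{i+1})$ with $0<i<m$ is combined with every pair $(b_j,b_{j+1})$ with $0<j<m'$. Since $w_{ij}$ is a positive multiple of its vertex, $|\det N_{v_{ij}}|=w_{ij}(\mathbf 1)$, where $\mathbf 1\in V$ is the constant function. This removes the absolute value from eq.~\eqref{eq:lawrence}. The contribution of the candidate becomes
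\[
\sum_i\sum_j\Phi\bigl((a_i,a_{i+1}),(b_j,b_{j+1})\bigr),
\]
where $\Phi$ is a rational function of bounded degree on $\R^{10}\times\R^{10}$. For eq.~\eqref{eq:facet} we need the individual row sums or column sums of four such functions.

\subsection{Evaluation in several variables}

In~\cite{MA} the denominators depend on one parameter from each side, and univariate evaluation applies. Ours depend on several. We therefore add the fractions in small groups, and evaluate the results by matrix multiplication, in the manner of~\cite{NZ,Williams}.

\begin{Lemma}\label{lem:multipoint}
Let $d$ be fixed, and let $\Phi$ be a quotient of polynomials of bounded degree on $\R^d\times\R^d$. Given sets $U,U'$ of at most $m$ points, we can compute $\sum_{u'\in U'}\Phi(u,u')$ for all $u\in U$, or detect a zero denominator, using $\O(m^{2-1/(10d)}\log^2m)$ operations.
\end{Lemma}

\begin{proof}
Divide $U'$ into groups of at most $g=\lceil m^{1/(10d)}\rceil$ points. Treating $u$ as symbolic, bring the fractions of each group over the product of their denominators. This gives $\O(m/g)$ polynomials of degree $\O(g)$, with $M=\O(g^d)=\O(m^{0.1})$ coefficients each, at total cost $\O(mM)$.

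Their values on $U$ are the entries of the product of an $m\times M$ matrix of monomials and an $M\times\O(m/g)$ matrix of coefficients. Coppersmith~\cite{Coppersmith} multiplies an $N\times N^{0.17}$ matrix by an $N^{0.17}\times N$ matrix in $\O(N^2\log^2N)$ operations. We need $\O(g)$ such products with $N=\lceil m/g\rceil$, followed by $\O(m^2/g)$ zero tests, divisions, and additions.
\end{proof}

\subsection{Putting it together}
\label{sec:together}

Take $\xi=(1,t,t^2,t^3)$, for a random integer $t\in[1,n^4]$. Each edge makes some $\gamma_p(v)$ vanish for at most three values of $t$, and we restart if a denominator is zero. We sum directly over the explicit list of Lemma~\ref{lem:decompose}, and apply Lemma~\ref{lem:multipoint} to each surviving candidate. The expected cost of the latter is
\[
\O\bigl((n^2/r^2)\,R^{1.99}\log^2n\bigr)=\O(n^{2-\delta})
\]
for small $\delta$. This evaluates eq.~\eqref{eq:lawrence}, and eq.~\eqref{eq:facet} for all $p$.

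For degenerate input, we run section~\ref{sec:cliques} under a standard symbolic perturbation~\cite{EC}. We replace the $i$th constraint $p_i$ by
\[
p_i+\eps z_i\mathbf 1+\eps^2(i,i^2,i^3,i^4,i^5),
\]
where $\eps>0$ is infinitesimal and the $z_i$ are random integers in $[1,n^5]$. The last term ensures general position. The perturbed vertices stay bounded as $\eps\to0$. So if the original normals at one of them satisfy a dependence $\sum\mu_in_{p_i}=0$, then $\sum\mu_iz_i=0$. Over all quadruples, this has probability $\O(1/n)$. We evaluate the sums at $\eps=0$, again restarting on a zero denominator. The volume and the facet volumes are continuous at $\eps=0$, so the results are exact.

Given points instead of halfspaces, move their centroid to the origin and use them as normals $n_p$, with $\beta_p=1$. Their hull is the polar of $P$. Its volume is $\frac1{24}\sum_v|\det N_v|$, summed over the perturbed vertices and evaluated at $\eps=0$, which is another sum of the same type.

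To test whether the hull is simplicial, delete the constraints whose facet volume is zero, and run the algorithm again. If $P$ is simple, no perturbed edge shrinks to a point as $\eps\to0$. If a vertex of $P$ lies on five or more facets, several perturbed vertices converge to it. By (F1) they are connected, so some edge does shrink.

An edge shrinks exactly when the bracket of the five constraints at its two ends vanishes at $\eps=0$. We check this directly for the edges at listed vertices. Inside a candidate the relevant brackets are nonnegative, so the positivity test of Lemma~\ref{lem:list}, applied at $\eps=0$, decides the question. If $P$ is simple, the decomposition also gives its number of vertices, which is the number of facets of the hull. Theorem~\ref{thm:volume} follows.

\section{Discussion}

The Voronoi diagram of $n$ sites in $\R^3$ can also have quadratic complexity. Associate with a site $s$ the constraint $z-2\langle s,x\rangle+\|s\|^2\ge0$ on $(x,z)\in\R^3\times\R$. Add the six walls of a box and a large upper bound on $z$. The facet of $s$ projects to its Voronoi cell within the box, and the left side of eq.~\eqref{eq:facet} is the volume of that projection. We obtain:

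\begin{Theorem}
Given $n$ sites and a box in $\R^3$, the volumes of all the Voronoi cells, clipped to the box, can be computed using $\O(n^{2-\delta})$ expected operations.
\end{Theorem}

Power diagrams are handled by changing the constant terms. Lemma~\ref{lem:regular} also shows that a simple $4$-polytope with $n$ facets has $\O(n^{2-\delta})$ two-dimensional faces other than quadrilaterals. Nevo, Santos, and Wilson~\cite{NSW}, answering a question of Ziegler, showed that there can be $\Omega(n^{3/2})$.

Our $\delta$ depends on a Ramsey number and is extremely small, so the algorithms are of theoretical interest only. Is $3/2$ the right exponent in Theorem~\ref{thm:erickson}? Can the volume be computed in $\O(n^{d/2-\delta})$ operations in every even dimension $d\ge4$?

\end{document}
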